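\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Singular Ricci flows with nonnegatively curved blowups]{Uniqueness and stability of singular Ricci flows with nonnegatively curved blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension, that a Ricci flow through singularities is determined by its initial condition as soon as all of its blowup limits are $\kappa$-solutions with nonnegative sectional curvature, and we give a stability estimate that is linear in the initial error. This removes the isotropic curvature conditions from a theorem of Haslhofer, and in particular allows bubble-sheets. The proof uses neither symmetry nor a classification of the models. It rests on a Liouville theorem for the Lichnerowicz heat equation, and on a rigidity theorem for $\kappa$-solutions that is obtained by sliding distance nonincreasing harmonic map heat flows in time.
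\end{abstract}

\maketitle

\section{Introduction}

Perelman \cite{Per} predicted that there is a canonical way to continue a 3-dimensional Ricci flow through its singularities. Such flows were constructed by Kleiner-Lott \cite{KL}, and Bamler-Kleiner \cite{BK} proved that they are unique and stable. Haslhofer \cite{Has} carried the latter result over to higher dimensional flows whose singularities are modelled on $\kappa$-solutions that are uniformly PIC and weakly PIC2. These models are rotationally symmetric by \cite{BN,BDNS}, and his argument depends on this: the caps have to be Bryant solitons, and the linear theory uses a version of the Anderson-Chow estimate \cite{AC} that requires a vanishing Weyl tensor. It therefore does not reach the bubble-sheet $\mathbb{R}^2\times S^2$, the steady solitons of Lai \cite{Lai}, or the bubble-sheet ovals from \cite{Has4d}. Uniqueness in the presence of such models was raised as a problem in \cite{Has4d}.\\

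In this paper, we prove uniqueness and stability for arbitrary nonnegatively curved models. We work with the Ricci flow spacetimes $(\M,\ft,\partial_\ft,g)$ from \cite{KL}. Thus, the level sets $\M_t$ of $\ft$ are $n$-manifolds, $\M_0$ is the boundary, and the metrics evolve by Ricci flow along the worldlines, i.e.\ the integral curves of $\partial_\ft$. Completeness means that worldline segments of finite duration and spatial curves of finite length have endpoints whenever $|\Rm|$ is bounded along them. By a \emph{$\kappa$-solution} we mean a connected, complete, nonflat ancient Ricci flow with bounded nonnegative sectional curvature that is noncollapsed at all scales. A \emph{singular Ricci flow} is a complete Ricci flow spacetime with compact initial time-slice that has the following property: whenever $\ft(x_i)$ is bounded and $|\Rm|(x_i)\to\infty$, the flows rescaled by $|\Rm|(x_i)$ subconverge smoothly, on backward parabolic neighborhoods of $x_i$, to a $\kappa$-solution.

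\begin{theorem}[uniqueness of singular Ricci flows]\label{thm_uniq}
Let $\M$ and $\M'$ be singular Ricci flows. Then every isometry between their initial time-slices extends in exactly one way to a diffeomorphism $\M\to\M'$ that preserves the time functions, the time vector fields and the metrics.
\end{theorem}

This contains the uniqueness theorem from \cite{Has}.\footnote{We read the definition in \cite{Has} with $\kappa$ fixed on bounded time intervals, so that its models are compact modulo scaling. It only asks for closeness of time-slices. However, this gives $|\nabla R|^2\leq CR^3$ and $-o(1)R^2\leq\partial_tR\leq CR^2$ at high curvature, so blowup sequences subconverge to ancient flows with bounded curvature, and these are $\kappa$-solutions by backward uniqueness \cite{Kot}.} It also allows all cylinders $\mathbb{R}^j\times S^{n-j}$, and all caps and ovals with bounded nonnegative curvature, although these are not classified even for $n=4$. Unlike the class in \cite{Has}, ours is closed under products:

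\begin{cor}[well-posedness for products]\label{cor_prod}
If finitely many closed Riemannian manifolds each admit a singular Ricci flow, then their Riemannian product admits exactly one, namely the product of these flows.
\end{cor}

By \cite{KL,BKc}, this applies for instance to all products of closed 3-manifolds and flat tori. Already on $M^3\times S^1$, a neck-pinch of $M$ produces bubble-sheets.\\

As in \cite{BK,Has}, we deduce uniqueness from a stability estimate. Call a set $\K$ of $\kappa$-solutions a \emph{compact family} if it is closed under parabolic rescaling, time translation and restriction to earlier final times, and if every sequence in $\K$, based at points where $|\Rm|=1$, subconverges to a member of $\K$. A spacetime is \emph{$(\K,\eps)$-canonical below scale $r$ on $[0,T]$} if at every point with $\ft\leq T$ and $|\Rm|\geq r^{-2}$ the flow rescaled by $|\Rm|$ is $\eps$-close to a member of $\K$. Here, closeness is measured in $C^{\lfloor1/\eps\rfloor}$ on the backward parabolic ball of radius $1/\eps$.

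\begin{theorem}[stability of singular Ricci flows]\label{thm_stab}
For every compact family $\K$ and every integer $k$ there are $\eps>0$ and $E,m<\infty$, and for every closed $(M,g_0)$, $r>0$ and $T<\infty$ there is in addition a $C<\infty$, such that the following holds. Let $\M$ and $\M'$ be complete Ricci flow spacetimes that are $(\K,\eps)$-canonical below scale $r$ on $[0,T]$, with $\M_0=(M,g_0)$. Let $\phi_0:\M_0\to\M_0'$ be a diffeomorphism with $\|\phi_0^*g_0'-g_0\|_{C^m}\leq\delta$, where $0<\delta\leq1/C$. Then $\phi_0$ extends to a time-preserving diffeomorphism $\phi$ between open subsets of $\M_{[0,T]}$ and $\M'_{[0,T]}$ that contain all points with $C\delta(1+|\Rm|)^E\leq1$, and all spacetime derivatives of order at most $k$ of $\phi^*g'-g$ and $\phi^*\partial_\ft'-\partial_\ft$ are bounded by $C\delta(1+|\Rm|)^E$.
\end{theorem}

Note that the precision $\eps$ is fixed. As in \cite[Theorem 1.7]{BK}, both flows are required to be canonical below a common scale.\\

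From \cite{BK} we take the polynomial weight, and the idea of reducing stability to a linear Liouville theorem and a rigidity statement for caps. We prove both ingredients for all models, in Theorem \ref{thm_liou} (Liouville theorem) and Theorem \ref{thm_rig} (rigidity of models). The first uses that the Lichnerowicz heat equation preserves positivity, see Ni \cite{Ni}, with the Ricci tensor as a barrier, as in work of Brendle \cite{Bre}. The second builds on the observation of Lee-Tam \cite{LT} that the harmonic map heat flow coupled to Ricci flow controls the Lipschitz constant of maps into nonnegatively curved targets. We turn this into a comparison principle by shifting the target in time, in the spirit of Hershkovits-White \cite{HW}. A related rigidity result, for asymptotically cylindrical $\kappa$-solutions with dominant linear mode, was recently obtained by Bamler-Lai \cite{BL}. Finally, instead of constructing the comparison map on a domain with boundary, we show that any comparison map can be replaced by a better one. The argument does not use the results of \cite{BK}, so it also gives a short proof in dimension three for compact initial data.\\

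Let us also say what we do not prove. The conjecture from \cite{Has} that spherical and neck tangent flows force canonical neighborhoods is not settled here. In dimension four, the proof of \cite[Theorem 1.8]{Has4d} derives from a classification conjecture that all blowup limits near cylindrical singularities are $\kappa$-solutions, and Theorem \ref{thm_uniq} (uniqueness) supplies the step from there to uniqueness. Moreover, bounded curvature of the blowup limits is part of our hypothesis, and we do not know whether it is automatic for $n\geq4$.

\section{The proofs}

Throughout, $\K$ is a compact family, and its members are called \emph{models}. We write $\square=\partial_t-\Delta$, $D_t$ for Uhlenbeck's time derivative, and $\nu_{x,t;s}$ for the conjugate heat kernel measures. We freely use interior parabolic estimates, the maximum principle for bounded solutions on complete flows with bounded curvature, and the uniqueness of such flows \cite{CZ}.

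\subsection{Properties of the models}
On a model $R$ is positive and comparable to $|\Rm|$, and we set $\rho=R^{-1/2}$. By compactness, the injectivity radius and all curvature derivatives are controlled at scale $\rho$. An \emph{eternal model} is an eternal flow with bounded curvature whose restrictions to the intervals $(-\infty,t]$ are models. If $t_j\to-\infty$, then the unrescaled flows $(N,g_{t_j+t},x_j)$ subconverge to an eternal model or to Euclidean space. In the first three subsections, constants may depend on the models at hand.

\begin{lemma}[curvature moments]\label{lem_mom}
For $p\geq1$, the function
\[
G_p(x,t)=\int_{-\infty}^t\int R^{p+1}\,d\nu_{x,t;s}\,ds
\]
satisfies $\square G_p=R^{p+1}$ and $C^{-1}R^p\leq G_p\leq CR^p$. Moreover, we have $\int R^p\,d\nu_{x,t;s}\leq C(1+t-s)^{-p}$.
\end{lemma}

\begin{proof}
From $\square R\geq\frac2nR^2$ we get $G_1\leq\frac n2R$, and by Jensen's inequality
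\begin{equation}\label{eq_first}
\int R\,d\nu_{x,t;s}\leq\frac{n}{2(t-s)}.
\end{equation}
Since $R$ is bounded, $G_p\leq CR$. The lower bound for $G_p$ follows from bounded geometry at scale $\rho$.

If the upper bound fails, then the finite numbers $Q_j=\sup\,(G_p-1/j)/R^p$ tend to infinity. Choose points $x_j$ where the quotient is at least $Q_j/2$, and set $u_j=(G_p-1/j)_+/(Q_jR(x_j)^p)$. In the flows rescaled by $R(x_j)$ we have $0\leq u_j\leq R^p$, $u_j(x_j)\geq1/2$ and $\square u_j\leq R^{p+1}/Q_j$. The upper limit of the $u_j$ is thus a viscosity subsolution $u\leq R^p$ on a model, with $u(x,0)\geq1/2$. This model has bounded curvature, so \eqref{eq_first} gives $u(x,0)\leq\int R^p\,d\nu_{x,0;s}\to0$ as $s\to-\infty$, a contradiction.

Finally, $m(s)=\int G_p\,d\nu_{x,t;s}$ is bounded and satisfies $m'\geq cm^{1+1/p}$, which gives the last assertion.
\end{proof}

\begin{lemma}[low curvature regions]\label{lem_low}
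Let $N$ be a model and $c>0$.
\begin{enumerate}
\item The spacetime region $\{R<c\}$ is connected.
\item If $\ell\geq1$ and the flow exists until time $t+2n\ell$, then $\{R\leq1/\ell\}$ is $C\ell$-dense at time $t$.
\item A time-independent local isometry $\Psi$ of $N$ with $d(\Psi x,x)\leq CR$ on $\{R<c\}$ is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a component $U$, the function $u=(c-R)1_U$ is a bounded subsolution. Hence $\lim_{s\to-\infty}\int u\,d\nu_{\cdot\,;s}$ is a bounded ancient solution of the heat equation that lies above $u$. By the gradient estimate it is a positive constant. This forces $\nu_{x,t;s}(U)\to1$, which can hold for only one component.

(2) Laplace comparison and the distance distortion estimate give $\square(1+d(x,\cdot)^2)^{1/2}\geq-C$. Thus $\int d_t(x,\cdot)\,d\nu_{x,t+2n\ell;t}\leq C\ell$. Together with \eqref{eq_first} and Markov's inequality this yields the claim.

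(3) As $t\to-\infty$, the diameter of a bounded set grows at most linearly, so its volume grows at most polynomially. Along a worldline on which $R$ is bounded away from zero, the volume element grows exponentially. Hence $\liminf_{t\to-\infty}R(x,t)=0$ for almost every $x$. Since $d_t(\Psi x,x)$ is nonincreasing in $t$, all these points are fixed.
\end{proof}

\begin{lemma}[contractibility]\label{lem_contr}
For every model and every $r$ there is an $r'$ such that, at all sufficiently negative times, every ball of radius $r$ can be contracted to a point by an $r'$-Lipschitz homotopy. On an eternal model this holds at all times.
\end{lemma}

\begin{proof}
By compactness it suffices to show that every eternal model $N$ is contractible. By \cite[Theorem 2.3]{Ni}, a simply connected complete Ricci flow with bounded nonnegative sectional curvature splits isometrically into a compact factor and a factor diffeomorphic to a Euclidean space. A compact factor of positive dimension would be nonflat and become singular in finite time. Hence the universal cover $\tilde N$ is contractible.

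Next, $\pi_1(N)$ is finite, by the following argument of Bamler \cite{Bam2}. Recall from \cite{Bam1} that $\nu_{x,0;-\tau}$ has variance at most $C\tau$, and that $W_1(\nu_{x,0;-\tau},\nu_{y,0;-\tau})\leq d_0(x,y)$. Using also \eqref{eq_first}, choose $z\in\tilde N$ with $R(z,-\tau)\leq C/\tau$ and $\int d(z,\cdot)\,d\nu_{x,0;-\tau}\leq C\sqrt\tau$. Given finitely many deck transformations, for large $\tau$ they move $z$ by at most $C\sqrt\tau$ at time $-\tau$. The images are $c\sqrt\tau$-separated by the injectivity radius bound, so volume comparison bounds their number.

A finite group acting freely on a contractible manifold is trivial, so $N=\tilde N$.
\end{proof}

\begin{lemma}[volume rigidity]\label{lem_vol}
Let $\Psi$ be a smooth $1$-Lipschitz self-map of a time-slice of an eternal model, with $d(\Psi x,x)\leq CR^n$ on $\{R<c\}$. Then $\Psi$ is a local isometry.
\end{lemma}

\begin{proof}
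By Lemma \ref{lem_low}(2), $\Psi$ has bounded displacement. Using Lemma \ref{lem_contr} over the skeleta of a triangulation, it is properly homotopic to the identity, and hence surjective.

Fix a point $o$ and a large $\ell$. The set $\{R\leq1/\ell\}$ is $K\ell$-dense, with $K$ independent of $\ell$. Let $b$ be the distance from $\{R\leq1/\ell\}\setminus B(o,10K\ell)$, and let $W_a=\{b>a\}$. For $2K\ell\leq a\leq3K\ell$ we have $B(o,7K\ell)\subset W_a\subset B(o,11K\ell)$. Moreover, $b\circ\Psi\leq b+e$ with $e=C\ell^{-n}$, so $W_{a+e}\subset\Psi(W_a)$ by surjectivity. Therefore
\[
\int_{W_a}(1-|\det d\Psi|)\leq\mathrm{Vol}(W_a\setminus W_{a+e}).
\]
For a suitable $a$ the right side is at most $Ce\ell^{n-1}=C/\ell$. Letting $\ell\to\infty$ we get $|\det d\Psi|=1$, which implies the assertion.
\end{proof}

\begin{lemma}[touching]\label{lem_touch}
Let $P\geq0$ be a symmetric $2$-tensor on an eternal model with $(D_t-\Delta)P\geq0$. Suppose that $P\geq a\Rc-CR^qg$ on $\{R<c\}$, where $a>0$ and $q>1$. Then on every time-slice $\ker P$ is a flat parallel subbundle, on which $(D_t-\Delta)P$ vanishes.
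\end{lemma}

\begin{proof}
By Hamilton's strong maximum principle \cite[Section 8]{Ham}, $\ker P$ is parallel and $(D_t-\Delta)P$ vanishes on it. The universal cover of the time-slice thus splits as $N_1\times N_2$ with $TN_1=\ker P$, and $R=R_1+R_2$. By Lemma \ref{lem_low}(2) we have $\inf R_1=\inf R_2=0$. The hypothesis gives $R_1\leq C(R_1+R_2)^q$ on $\{R<c\}$. Letting $R_2\to0$, we see that $R_1$ omits an interval $(0,c')$. Since $N_1$ is connected, $R_1\equiv0$, so $N_1$ is flat.
\end{proof}

\subsection{The Liouville theorem}
The following generalizes \cite[Theorem 9.8]{BK} to all models.

\begin{theorem}[Liouville theorem]\label{thm_liou}
Let $h$ solve $D_th=\Delta h+2\Rm(h)$ on a model. If $|h|\leq CR^q$ for some $q>1$, then $h=0$.
\end{theorem}

\begin{proof}
Fix $1<p<q$. By Lemma \ref{lem_mom} (curvature moments), the solution of the heat equation that equals $R^p$ at time $s$ is bounded by $\bar w(t-s)$, where
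\begin{equation}\label{eq_wbar}
\bar w(\tau)=C(1+\tau)^{-p},\qquad K:=\int_0^\infty\bar w<\infty.
\end{equation}
Since the sectional curvature is nonnegative, $P\geq0$ implies $\Rm(P)\geq0$, so the tensor maximum principle applies to our equation. For functions $w(x,t)$ and $A(t)$ we have
\begin{equation}\label{eq_barrier}
(D_t-\Delta-2\Rm)(wg+A\Rc)=(\square w)g+(\dot A-2w)\Rc.
\end{equation}
Hence, if $h\leq A\Rc+\beta R^pg$ at time $s$, with constants $A$ and $\beta>0$, then $h\leq(A+2\beta K)\Rc+\beta\bar w(t-s)g$ afterwards. If the former holds along a sequence $s\to-\infty$, we conclude that $h\leq(A+2\beta K)\Rc$.

In particular, there is a least $A\geq0$ with $P:=A\Rc-h\geq0$. Suppose $A>0$. For small $\theta>0$, the inequality $h\leq(A-\theta)\Rc+\frac{\theta}{4K}R^pg$ must then fail at all sufficiently negative times. At a unit vector $v$ where it fails,
\[
P(v,v)+\tfrac{\theta}{4K}R^p<\theta\,\Rc(v,v).
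\]
This gives $R^p/4K\leq\Rc(v,v)\leq CR^q/(A-\theta)$, so $R$ and $\Rc(v,v)$ are bounded below independently of $\theta$. Letting $\theta\to0$ and $t\to-\infty$, we obtain an eternal model and a vector with $P(v,v)=0<\Rc(v,v)$. This contradicts Lemma \ref{lem_touch} (touching). Thus $h\leq0$, and likewise $-h\leq0$.
\end{proof}

\subsection{The rigidity theorem}
For a time-preserving local diffeomorphism $\phi$ between two flows we put $h=\phi^*g'-g$, $Y=\phi^*\partial_t'-\partial_t$, and
\[
[\phi]_k=\sum_{j+l\leq k}\rho^{j+2l}\big(|\nabla^j\partial_t^lh|+\rho|\nabla^j\partial_t^lY|\big).
\]
For two nearby maps we put $\D(\phi_1,\phi_2)=\rho^{-1}d(\phi_1,\phi_2)+|d\phi_1-d\phi_2|$, where the differentials are compared by parallel transport along the short geodesic.

\begin{theorem}[rigidity of models]\label{thm_rig}
Let $N$ and $N'$ be models with final time $0$, and let $E\geq n+1$. Let $\psi$ be a time-preserving map from $\{R<c\}$ to $N'$, and $\psi'$ one from $\{R'<c\}$ to $N$. Suppose that $[\psi]_4\leq CR^E$ and $d(\psi'\circ\psi,\id)\leq CR^{E-1/2}$, and that the same holds with the roles reversed. Then there is a diffeomorphism $\Phi:N\to N'$ with $\Phi^*g_t'=g_t$ for all $t$, and $\D(\Phi,\psi)\leq C'R^E$ on $\{R<c'\}$ for some $C',c'>0$.
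\end{theorem}

\begin{proof}
We consider the harmonic map heat flow into a time-shifted target,
\begin{equation}\label{eq_hm}
\partial_tf=\Delta_{g_t,\,g'_{t+A(t)}}f,\qquad t+A(t)\leq0.
\end{equation}
Evaluating primed quantities at time $t+A$, the Bochner formula reads
\begin{multline}\label{eq_boch}
\tfrac12\big((D_t-\Delta)f^*g'\big)(v,v)=-\sum_j|\nabla df(e_j,v)|^2\\
+\sum_j\Rm'(df\,v,df\,e_j,df\,e_j,df\,v)-(1+\dot A)\Rc'(df\,v,df\,v).
\end{multline}
If $f^*g'\leq\lambda g$, then the second sum is at most $\lambda\Rc'(df\,v,df\,v)$, since the sectional curvature is nonnegative. If $A=0$ and $h=f^*g'-g$ is small, then \eqref{eq_boch} takes the form
\begin{equation}\label{eq_h}
(D_t-\Delta)h=2(f^*\Rm')(h)+f^*\Rm'*h*h+\nabla h*\nabla h.
\end{equation}
Given $\Lambda$, a \emph{shifted flow} is a solution of \eqref{eq_hm}, either ancient or starting at some time $s$, with $0\leq A,\dot A\leq\Lambda$ and $f^*g'\leq(1+\dot A)g$. We decrease $c$ depending on $\Lambda$, and set $u=d_{t+A}(f,\psi)$.\\

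\emph{Step 1: distance from $\psi$.} For small $\gamma>0$, wherever $R\leq c$ and $0<u\leq\gamma\rho$ we have
\begin{equation}\label{eq_dist}
\square u\leq C(R^{E+1/2}+AR^{5/2})+C\gamma^2Ru.
\end{equation}
Indeed, let $\alpha$ be the unit speed geodesic from $f$ to $\psi$, and let $J_j$ be the Jacobi field with end values $df\,e_j$ and $d\psi\,e_j$. By the second variation formula,
\[
\square u\leq|\partial_t\psi-\Delta\psi|+\int_\alpha\Big(\sum_j\Rm'(J_j,\dot\alpha,\dot\alpha,J_j)-(1+\dot A)\Rc'(\dot\alpha,\dot\alpha)\Big).
\]
Up to an error $O(Ru^2)$, the $J_j$ are the columns of a convex combination of $df$ and $d\psi$, whose squared operator norm is at most $1+\dot A+CR^E$. So the integral is at most $CR^{E+1}u+CR^2u^3$. With target $g_t'$, the first term is $O(R^{E+1/2})$. Shifting the target changes it by the trace of $\int_t^{t+A}\partial_t\Gamma'$ with respect to $\psi_*g$. Since $\partial_t\Gamma'=O(R^{3/2})$ is trace-free by the Bianchi identity, and $\psi_*g=g'+O(R)$, this change is $O(AR^{5/2})$. This proves \eqref{eq_dist}.

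Let $p=3/2$; if $A\equiv0$ we also allow $p=E-1/2$. Fix $\gamma$ small, and let $M$ be large. We claim that if $u\leq\gamma\rho$ on $\{R\leq c_1\}$, where $c_1\leq c$, and if $u\leq MG_p$ on the parabolic boundary of this region, then
\begin{equation}\label{eq_mp}
u\leq MG_p\quad\text{on }\{R\leq c_1\}.
\end{equation}
Here we assume that $u$ is bounded on this region, and $u\leq CR$ in the ancient case. Indeed, by \eqref{eq_dist} and Lemma \ref{lem_mom} the function $z=(u-MG_p)_+$, extended by zero, satisfies $\square z\leq C\gamma^2Rz$. On a finite time interval this gives $z=0$. In the ancient case, with $S=\sup z/R$, Duhamel's formula and \eqref{eq_first} give $z\leq C\gamma^2SG_1\leq SR/2$, so again $z=0$.

Define
\[
\|f\|=\sup_{\{R\leq c\}}\min(u,\gamma\rho)/G_{3/2}.
\]
Whether this is finite, or bounded along a sequence, does not depend on $\gamma$ and $c$. If $f$ is ancient with constant shift and $\|f\|<\infty$, then \eqref{eq_mp} and interior estimates for $f-\psi$ show that, where $R$ is small,
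\begin{equation}\label{eq_close}
\D(f,\psi)\leq CR^2,\qquad\text{and}\qquad\D(f,\psi)\leq CR^E\ \text{ if }A=0.
\end{equation}

\emph{Step 2: zero shift.} Suppose that $f:N\to N'$ and $f':N'\to N$ are ancient shifted flows with $A=0$ and finite norms. We claim that $f$ is time-independent and an isometry, with inverse $f'$.

By \eqref{eq_close}, where $R$ is small $h=f^*g'-g$ is $O(R^E)$, and the $1$-Lipschitz map $\Psi=f'\circ f$ has displacement $O(R^{E-1/2})$. Take any points with $t_j\to-\infty$ and $R$ bounded below. By Lemma \ref{lem_low}(2), around these points $\Psi$ subconverges to a self-map of an eternal model, which is a local isometry by Lemma \ref{lem_vol} (volume rigidity). Since $\Psi^*g\leq f^*g'\leq g$, it follows that $h\to0$ at these points. Consequently $Q_j=\sup_{t\leq-j}|h|/R^2\to0$.

Suppose all $Q_j$ are positive. Rescale by $R(x_j)$ at points $x_j$ where the supremum is almost attained, and divide $h$ by $Q_jR(x_j)^2$. By \eqref{eq_h} we obtain in the limit a nonzero solution of the Lichnerowicz heat equation on a model, bounded by $R^2$. This contradicts Theorem \ref{thm_liou} (Liouville theorem).

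So $f$ is a local isometry, and hence static, at very negative times. By forward uniqueness it remains so. The same holds for $f'$, and Lemma \ref{lem_low}(3) shows that the two maps are inverse to each other.\\

\emph{Step 3: a priori estimate.} We claim that there is an $M_*$, depending on $\Lambda$, such that $\|f\|\leq M_*$ for ancient shifted flows with finite norm, and $\|f\|\leq M_*(1+\|f_s\|)$ for shifted flows starting at time $s$.

In the second case, if $\|f_s\|<\infty$, then $u$ is bounded where $R$ is small, because $f$ and $\psi$ move points by a bounded amount in bounded time. So $\|f\|<\infty$ by \eqref{eq_mp}. If the claim fails, there are thus flows $f_j$ whose finite norms $M_j$ tend to infinity, and whose initial norms, if any, are $o(M_j)$.

Let $c_j$ be a fixed small multiple of $M_j^{-1/2}$, so that $M_jG_{3/2}\leq\gamma\rho/2$ on $\{R\leq c_j\}$. If $\min(u,\gamma\rho)\leq M_jG_{3/2}/2$ held on $\{c_j\leq R\leq c\}$, then by \eqref{eq_mp} it would hold on $\{R\leq c\}$, contrary to the definition of $M_j$. So it fails at some point $x_j$. There $R$ is comparable to $c_j$, and $u/\rho$ is bounded below.

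Rescale by $R(x_j)\to0$. Then $\psi$ and $\psi'$ subconverge to mutually inverse static isometries between two models, which we use to identify both with a model $\hat N$. The rescaled shifts tend to zero, and so does $\int\dot A\,dt$. Hence the $f_j$ subconverge to a $1$-Lipschitz harmonic map heat flow $f:\hat N\to\hat N$ that moves the base point. If $f$ has an initial time, then it starts from the identity, and so it is the identity. If $f$ is ancient, then it has finite norm with respect to $\psi=\id$, and Step 2 with $f'=\id$ shows that it is the identity. Both cases are contradictory.\\

\emph{Step 4: existence.} Let $\mathcal A$ be the set of constants $A\geq0$ for which there is an ancient shifted flow with shift $A$ and finite norm, defined for $t<-A$. By Step 3 this set is closed. Let $\bar w$ and $K$ be as in \eqref{eq_wbar} with $p=3/2$. Suppose that along a sequence $s\to-\infty$ there are maps $f_s$, with bounded norms $\|f_s\|$ and bounded derivatives, such that
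\begin{equation}\label{eq_restart}
f_s^*g'_{s+A_0}\leq(1+\beta R^{3/2})g_s.
\end{equation}
We claim that then $A_0+\beta K\in\mathcal A$.

To see this, solve \eqref{eq_hm} from $f_s$ with $A(s)=A_0$ and $\dot A=\beta\bar w(t-s)$. Let $w\leq\dot A$ solve the heat equation with initial value $\beta R^{3/2}$. By \eqref{eq_boch}, the largest eigenvalue $\lambda$ of $f^*g'$ satisfies, in the barrier sense,
\[
\square(\lambda-1-w)\leq2(\lambda-1-w)\Rc'(df\,v,df\,v),
\]
where $v$ is a corresponding unit eigenvector. So $\lambda\leq1+w$. Hence the solution exists as long as $t+A\leq0$, and is a shifted flow. By Step 3 we can let $s\to-\infty$, which proves the claim.

Next, we show that $\mathcal A\neq\emptyset$. If two points of $\{R\leq c/2\}$ in the same time-slice are at bounded distance, then so are their images under $\psi$. Indeed, in any limit of such configurations, Lemma \ref{lem_low}(1) joins the two points by a spacetime path in $\{R<3c/4\}$, along which $\psi$ has bounded derivatives.

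For very negative $s$, triangulate $(N,g_s)$ by uniformly bilipschitz simplices, so small that those meeting $\{R\leq c/4\}$ lie in $\{R\leq c/2\}$. On these simplices use $\psi$. Send every other vertex to the $\psi$-image of a nearest point of $\{R\leq c/4\}$, which lies at bounded distance by Lemma \ref{lem_low}(2). Extend over the skeleta using Lemma \ref{lem_contr} (contractibility), and mollify. The resulting maps $f_s$ have uniformly bounded derivatives and agree with $\psi$ on $\{R\leq c/8\}$. So they satisfy \eqref{eq_restart} with $A_0=0$ and some fixed $\beta$.\\

\emph{Step 5: sliding.} Suppose that $A=\min\mathcal A>0$. Let $f$ be a corresponding flow, and let $P=g-f^*g'_{t+A}\geq0$. By \eqref{eq_boch} we have $(D_t-\Delta)P\geq0$. By \eqref{eq_close}, where $R$ is small,
\begin{equation}\label{eq_exp}
P=2A\Rc+O(R^2),\qquad f^*\Rc'_{t+a}=\Rc+O(R^2)\quad(0\leq a\leq A).
\end{equation}
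For small $\theta>0$, by minimality $f$ violates \eqref{eq_restart} with $A_0=A-\theta$ and $\beta=\theta/2K$ at all sufficiently negative times. At a unit vector $v$ where this happens,
\[
P(v,v)+\tfrac{\theta}{2K}R^{3/2}<2\theta\mu,
\]
where $\mu$ is the average of $\Rc'_{t+a}(df\,v,df\,v)$ over $a\in[A-\theta,A]$. Thus $\mu>R^{3/2}/4K$, while \eqref{eq_exp} gives $(A-\theta)\mu\leq CR^2$ if $R$ is small. So $R$ and $\mu$ are bounded below independently of $\theta$.

Letting $\theta\to0$ and $t\to-\infty$, we obtain a flow $f$ on an eternal model and a vector with $P(v,v)=0<\Rc'(df\,v,df\,v)$. By Lemma \ref{lem_touch} (touching), $v$ extends locally to a parallel section of $\ker P$, on which the right side of \eqref{eq_boch} vanishes. Hence $df\,v$ is parallel, and $\Rc'(df\,v,df\,v)$ equals the second sum in \eqref{eq_boch}. But this sum vanishes if $df\,v$ is parallel, a contradiction.

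Therefore $0\in\mathcal A$, and likewise with the roles of $N$ and $N'$ reversed. Step 2 and \eqref{eq_close} now give the theorem.
\end{proof}

\subsection{Improving comparison maps}
Let $\M$, $\M'$ and $\phi_0$ be as in Theorem \ref{thm_stab} (stability), with $k\geq5$, and with $\eps$ and $\delta$ small. We only consider times up to $T$. For a large constant $H$, we redefine the scale on both flows by
\[
\sigma=|\Rm|+H,\qquad\rho=\sigma^{-1/2}.
\]

\begin{lemma}[bounded geometry]\label{lem_geo}
In both flows the sets $\{|\Rm|\leq K\}$ are compact, and every point can be joined to the initial time-slice. There is a $t_0\in(0,T/4]$ such that both flows are ordinary compact Ricci flows on $[0,4t_0]$. For all large $H$, at every point with $\ft\geq t_0$ the flow rescaled by $\sigma$ is $\eps$-close to a model or to Euclidean space. Here, $t_0$ and the threshold for $H$ depend only on $\K,\eps,(M,g_0),r,T$.
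\end{lemma}

\begin{proof}
By \eqref{eq_first} and compactness of $\K$, every point $x$ with $|\Rm|\geq r^{-2}$ can be joined, by a path in its past of bounded rescaled length, to a point that has at most half the curvature and is earlier by at least $|\Rm|(x)^{-1}$. At such $x$ we also have scale invariant bounds for the derivatives of the curvature. Consequently, by completeness, any other point can be followed backwards along its worldline with bounded curvature for time $cr^2$, or until time $0$.

Iterating, every point with $|\Rm|\leq K$ is joined to the initial time-slice by a path of bounded length, in a uniform neighborhood of which the curvature is bounded. This gives compactness, shows that for small times there is nothing besides the ordinary flow, and by volume comparison bounds the injectivity radius from below on $\{|\Rm|\leq r^{-2}\}$. So the last assertion holds on this set for large $H$. Elsewhere it holds by assumption.
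\end{proof}

Fix such an $H$ with $H\geq\eps^{-2}\max(1,t_0^{-1})$. Let $\psi_0$ be the extension of $\phi_0$ along worldlines to $[0,4t_0]$. By DeTurck's trick, if $m$ is large depending on $k$, then $[\psi_0^{\pm1}]_{k+1}\leq\eta:=C\delta$. For an exponent $E$ to be chosen, define on both flows the weight
\[
\omega=\eta\,(e^{H\ft}\sigma)^E.
\]
We take $\delta$ so small that $\eta(e^{HT}H^2)^E\leq1$. Then
\begin{equation}\label{eq_weight}
\eta\leq\eps\omega,\qquad\sigma\geq\omega^{1/E}H^2.
\end{equation}
In the rest of this subsection, unless stated otherwise, constants depend only on $\K$, $E$ and $k$, and $\eps$ is small depending on these.

Along any sequence of such data with $\eps_i\to0$, and for any points $x_i$ with $\ft\geq t_0$, the flows rescaled by $\sigma(x_i)$ subconverge to a model or to Euclidean space. On the limit we have $\sigma=|\Rm|+a$ for some $a\in[0,1]$, and
\begin{equation}\label{eq_hat}
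\omega/\omega(x_i)\to\hat\omega=(e^{at}\sigma)^E.
\end{equation}
By \eqref{eq_first}, $e^{at}\sigma$ takes arbitrarily small values at arbitrarily negative times. Hence there is an $L=L(\K)$ such that every $x$ with $\ft(x)\geq2t_0$ has a \emph{predecessor} $x^-$, namely a point with
\[
\omega(x^-)\leq2^{-E}\omega(x),\qquad\ft(x^-)\leq\ft(x)-\rho(x)^2,
\]
that is joined to $x$ by a path in its past with $\int(\rho^{-1}ds+\rho^{-2}|dt|)\leq L$.

\begin{lemma}[propagation]\label{lem_prop}
One can choose $E\geq n+1$, depending only on $\K$, and $C_0,c_*>0$ such that the following holds. Let $x=x^0,\ldots,x^j$ be successive predecessors. Let $\phi_1,\phi_2$ be maps into $\M$ or $\M'$ with $[\phi_1]_2,[\phi_2]_2\leq b\,\omega$ near the connecting paths. Then $\D=\D(\phi_1,\phi_2)$ satisfies
\[
\frac{\D}{\omega}(x)\leq C_0b+2^{-j}\frac{\D}{\omega}(x^j),
\]
provided that the right side is at most $c_*/\omega(x)$.
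\end{lemma}

\begin{proof}
In coordinates, a map $\phi$ satisfies
\begin{equation}\label{eq_prol}
\partial^2\phi=\Gamma_{g+h}*\partial\phi-\Gamma'(\phi)*\partial\phi*\partial\phi,\qquad\partial_t\phi=-d\phi(Y).
\end{equation}
If $[\phi]_2$ is small, then $\sigma\circ\phi$ is close to $\sigma$, so the target has bounded geometry at scale $\rho$. Hence, as long as $\D$ is small,
\[
\rho|\nabla\D|+\rho^2|\partial_t\D|\leq C(\K)\,(\D+[\phi_1]_1+[\phi_2]_1).
\]
Along the path to $x^-$ the function $\sigma$ changes by a bounded factor. Integration gives $\D(x)\leq C_1\D(x^-)+C(E)b\,\omega(x)$, with $C_1=C_1(\K)$. Choose $2^E\geq2C_1$ and iterate, starting from $x^j$. The proviso keeps $\D$ small throughout.
\end{proof}

\begin{lemma}[smoothing and patching]\label{lem_smooth}
There is a $\theta>0$ such that the following holds for small $b$, for $\ft(x)\geq2t_0$, and for the backward parabolic balls $P_j=P(x,j\theta\rho(x))$.
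\begin{enumerate}
\item If $[\phi]_2\leq b$ on $P_2$, then there is a smooth map $\tilde\phi$ on $P_1$ with $[\tilde\phi]_{k+1}+\D(\phi,\tilde\phi)\leq Cb$.
\item If $[\phi_1]_{k+1},[\phi_2]_{k+1},\D(\phi_1,\phi_2)\leq b$ on an open subset of $P_1$, then there $\phi_1$ and $\phi_2$ are $Cb$-close in $C^{k+2}$, in normal coordinates at scale $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $\rho(x)=1$. Subtracting and differentiating the equations \eqref{eq_prol} gives (2). They also show that $|\partial_t\phi-\Delta\phi|\leq Cb$ in (1). By the implicit function theorem in $W^{2,1}_p$ with $p>n+2$, the harmonic map heat flow on $P_2$ with initial and boundary data $\phi$ has a solution $\tilde\phi$ with $\D(\phi,\tilde\phi)\leq Cb$. It has uniformly bounded derivatives in the interior. So \eqref{eq_h} is a homogeneous linear system with smooth coefficients for its $h$, and its $Y$ is linear in $\nabla h$. Interior estimates give (1).
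\end{proof}

A \emph{comparison up to time $T'\in[4t_0,T]$} is a pair of time-preserving local diffeomorphisms $\psi$ and $\psi'$, from the sets $\{\omega<1,\ \ft\leq T'\}$ in $\M$ and $\M'$ into the respective other flow, that satisfy $[\,\cdot\,]_k\leq\omega$ and agree with $\psi_0^{\pm1}$ for $\ft\leq2t_0$. Applying Lemma \ref{lem_prop} to a chain of predecessors that ends in $\{\ft\leq2t_0\}$, we see that for a small $c_0>0$ any comparison satisfies
\begin{equation}\label{eq_inv}
\D(\psi'\circ\psi,\id),\ \D(\psi\circ\psi',\id)\leq C\omega\qquad\text{on }\{\omega\leq c_0\}.
\end{equation}
We take $c_0\leq c_*/2C_0$, and so small that chains starting in $\{\omega\leq c_0\}$ stay in $\{\omega<1\}$.

\begin{prop}[improvement]\label{prop_imp}
If there is a comparison up to time $T'$, then there is one whose maps are smooth, are defined on $\{\omega<2,\ \ft\leq T'\}$, and satisfy $[\,\cdot\,]_{k+1}\leq\omega/2$.
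\end{prop}

\begin{proof}
By symmetry it suffices to improve $\psi$. A \emph{$\zeta$-chart at $x$} is a time-preserving map $\phi$ on $P(x,\rho(x)/\zeta)$ with $[\phi]_2\leq\zeta\omega$, such that $\D(\phi,\psi)\leq2C_0\omega$ at all points of its domain where $\omega\leq c_0$. We claim that for any $\zeta>0$, if $\eps$ is small enough, then every $x$ with $\omega(x)\leq4$ and $\ft(x)\leq T'$ has a $\zeta$-chart.

If $\ft(x)\leq3t_0$, then $\psi_0$ is such a chart, by \eqref{eq_weight} and Lemma \ref{lem_prop}. For the remaining points, consider a sequence of counterexamples $x_i$ with $\eps_i\to0$, and pass to a limit $N$ as in \eqref{eq_hat}. It suffices to find maps $\phi_i$ such that on every compact set, for large $i$,
\begin{equation}\label{eq_goal}
[\phi_i]_2=o(\omega),\qquad\D(\phi_i,\psi_i)\leq C_N\omega\ \text{ where }\hat\omega\leq c_N\text{ and }t\leq t_N,
\end{equation}
with constants that may depend on the limit but not on the compact set. Indeed, Lemma \ref{lem_prop}, with $b=1$ and $j$ large, then improves the second bound to $2C_0\omega$ on $\{\omega\leq c_0\}$.\\

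\emph{Case 1: $\omega(x_i)\to0$.} Then $\psi_i$ is defined on larger and larger sets, and $(h_i,Y_i)/\omega(x_i)$ subconverges in $C^4_{\mathrm{loc}}$ to a pair $(h,Y)$, bounded by $C\hat\omega$ in the scale invariant sense. With $V(h)=\operatorname{div}h-\frac12\nabla\operatorname{tr}h$, it solves the linearized Ricci flow equation
\[
(D_t-\Delta-2\Rm)h=-\mathcal L_{Y+V(h)}g.
\]
Solve $\partial_tX-\Delta X-\Rc(X)=Y+V(h)$ with zero data at time $s$, and let $s\to-\infty$. We have $\square|X|\leq C\hat\omega/\rho$. Using Lemma \ref{lem_mom} if $a=0$, and the factor $e^{Eat}$ if $a>0$, we get $|X|/\rho+|\nabla X|\leq C_N\hat\omega$.

The pair $\hat h=h+\mathcal L_Xg$, $\hat Y=Y-\partial_tX$ solves the same linearized equation. Since $V(\mathcal L_Xg)=\Delta X+\Rc(X)$, it satisfies $\hat Y+V(\hat h)=0$. So $\hat h$ solves the Lichnerowicz heat equation. If $a=0$, then $\hat h=0$ by Theorem \ref{thm_liou} (Liouville theorem). If $a>0$, then \eqref{eq_barrier} gives $\pm\hat h\leq Ce^{Eas}(g+2(t-s)\Rc)$ for all $s<t$, so again $\hat h=0$. Hence $\hat Y=0$ as well, and in particular $X$ is $C^4$. The maps $\phi_i=\psi_i\circ\exp(\omega(x_i)X)$ satisfy \eqref{eq_goal}.\\

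\emph{Case 2: $\omega(x_i)$ has a positive limit.} By \eqref{eq_weight} we have $a=0$, so $N$ is a model and $\omega$ converges to a multiple of $|\Rm|^E$. Choose $(y,t_N)$ with very small curvature, and corresponding points $y_i$. The rescaled flows $\M_i'$, based at $\psi_i(y_i)$, subconverge to a model $N'$ with final time $t_N$. By Lemma \ref{lem_low}(1) and \eqref{eq_inv}, the maps $\psi_i$ and $\psi_i'$ subconverge on the low curvature regions to maps between $N|_{t\leq t_N}$ and $N'$ that satisfy the hypotheses of Theorem \ref{thm_rig} (rigidity of models). Let $\Phi$ be the resulting isometry.

Since $\M_i'$ is complete and $|\partial_t\sigma|\leq C\sigma^2$, the convergence of $\M_i'$ extends forward, by a time depending only on $\sup_N|\Rm|$, to a complete flow with bounded curvature. By uniqueness, $\Phi$ remains an isometry. Repeating this, we reach time $0$. Composing $\Phi$ with the diffeomorphisms that realize the two convergences gives maps $\phi_i$ with \eqref{eq_goal}. This proves the claim.\\

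Now cover $\{\omega\leq3,\ \ft\leq T'\}$ with bounded multiplicity by balls $P(x_\alpha,\theta\rho(x_\alpha))$ with $\omega(x_\alpha)\leq4$, decreasing $\theta$ if necessary. Choose a subordinate partition of unity with scale invariant derivative bounds, and $\zeta$-charts $\phi_\alpha$ at the centers, using $\psi_0$ if $\ft(x_\alpha)\leq3t_0$.

Given a large $j$, for small $\zeta$ the chain of $j$ predecessors of a point in the overlap of two balls stays in the domains of both charts. It ends in $\{\omega\leq c_0\}$, where both charts are close to $\psi$. So Lemma \ref{lem_prop} gives $\D(\phi_\alpha,\phi_\beta)\leq C(\zeta+2^{-j})\omega$ on the overlap. Smooth the charts other than $\psi_0$ by Lemma \ref{lem_smooth}(1), and let $\phi$ be their center of mass with respect to the partition of unity. By Lemma \ref{lem_smooth}(2),
\[
[\phi]_{k+1}\leq C(\zeta+2^{-j})\omega.
\]
Choosing first $j$, then $\zeta$, and then $\eps$, this is at most $\omega/2$. Finally, $\phi=\psi_0$ for $\ft\leq2t_0$.
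\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
The maps $\psi_0^{\pm1}$ form a comparison up to time $4t_0$. Given a comparison up to time $T'<T$, apply Proposition \ref{prop_imp} (improvement). By Lemma \ref{lem_geo} (bounded geometry) and \eqref{eq_prol}, the improved maps have domains and images in fixed compact sets, and their $C^{k+2}$ norms are bounded independently of $T'$. So we can extend them beyond time $T'$ with bounded $C^{k+2}$ norms. Since they satisfy $[\,\cdot\,]_k\leq\omega/2$ on $\{\omega<2\}$, the extensions form a comparison up to time $\min(T'+\tau,T)$, with $\tau>0$ independent of $T'$. After finitely many steps we obtain a smooth comparison $(\psi,\psi')$ up to time $T$.

Let $\phi$ be the restriction of $\psi$ to $\{\omega<c\}$, with $c$ small. By \eqref{eq_inv}, two points with the same image are at distance at most $Cc\rho$, so they coincide, as $\psi$ is almost isometric at scale $\rho$. If $\omega(x')<c/4$, then $\psi(\psi'(x'))$ is within $Cc\rho$ of $x'$, so $x'$ lies in the image. Since $\omega\leq C\delta(1+|\Rm|)^E$, the theorem follows, with $E+k+1$ in place of $E$.
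\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_uniq}]
Fix $T$, and let $\K$ consist of all rescalings, time translates and restrictions of blowup limits of $\M$ and $\M'$ on $[0,T]$. By a diagonal argument $\K$ is a compact family. For every $\eps$, both flows are $(\K,\eps)$-canonical below some scale on $[0,T]$. Apply Theorem \ref{thm_stab} (stability) to the given isometry, and let $\delta\to0$. By Lemma \ref{lem_geo} (bounded geometry), the resulting maps and their inverses subconverge to a diffeomorphism $\M_{[0,T]}\to\M'_{[0,T]}$ that preserves all structures.

The set where two such diffeomorphisms have the same germ is open and closed, and contains $\M_0$. By Lemma \ref{lem_geo} it is everything. So the extension is unique, and the extensions for different $T$ are compatible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_prod}]
The products of the time-slices form a complete Ricci flow spacetime. Along a blowup sequence, each factor subconverges to a $\kappa$-solution or to Euclidean space, where we use Lemma \ref{lem_geo} (bounded geometry) for the factors whose curvature stays bounded. At least one limit is nonflat, so the product of the limits is a $\kappa$-solution. Hence the product is a singular Ricci flow, and it is the only one by Theorem \ref{thm_uniq} (uniqueness).
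\end{proof}

\end{document}
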